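\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{definition}{Definition}

\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\dP}{\,\mathrm{d}P}

\title{Rates of Escape and Non-Linearity for Lattices in Exotic Buildings\footnote{MSC 20E42 20F65 22E40 37A30}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A group acting properly and cocompactly on a thick, locally finite, irreducible Euclidean building of dimension two is shown to have only one length spectrum, up to a non-negative factor, in all of its actions on complete CAT(0) spaces. No transitivity is assumed for the building. As an application, it is shown that if the group has a linear representation with infinite image then the building is Bruhat--Tits. This was proved by Bader, Caprace and L\'ecureux in type $\widetilde{A}_2$, and is established here in the remaining types $\widetilde{C}_2$ and $\widetilde{G}_2$.
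\end{abstract}

\tableofcontents

\section{Introduction}

By a theorem of Tits, a thick, locally finite, irreducible Euclidean building of dimension at least three comes from an algebraic group over a local field (see \cite{Tits86} and \cite{Weiss}). In dimension two there are also `exotic' buildings, and some of them admit cocompact lattices (see \cite{Kantor}, \cite{Essert} and \cite{TMW}). These lattices resemble higher rank arithmetic groups. For example, they have property (T) (see \cite{Opp}). However, there is no ambient algebraic group with which to study them.

Bader, Caprace and L\'ecureux asked in \cite{BCL} when a cocompact lattice in an irreducible Euclidean building has a linear representation with infinite image. They answered the question for Bruhat--Tits buildings, and showed that there are no such representations for exotic buildings of type $\widetilde{A}_2$. Their argument ends with a characterization of Moufang projective planes by groups of projectivities. To our knowledge the other two types, $\widetilde{C}_2$ and $\widetilde{G}_2$, have remained open.

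In this work we settle all three types with one argument. We deduce the result from a non-linear statement, which is our main theorem: an equivariant map from the building to a complete CAT(0) space multiplies all large distances by the same constant, up to a sublinear error. This appears to be new for exotic buildings of type $\widetilde{A}_2$ as well.

The starting point is an idea from Lessa's work on rotation vectors \cite{Lessa}, which builds on \cite{Kai} and \cite{KM}. One pushes the orbits of a measure preserving system through a map into a non-positively curved space, obtains a rate of escape from the subadditive ergodic theorem, compares the past with the future, and then replaces each orbit by a geodesic which escorts it. We apply this to the translations acting on the space of flats of the building. For lattices in algebraic groups the use of such exponents goes back to Margulis' proof of superrigidity \cite{Mar}, and for recent applications of \cite{KM} to groups acting on CAT(0) spaces see \cite{HIJKW}.

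The ergodic theorem describes almost every flat, and the main difficulty is to describe all of them. We do this by replacing half of a flat by a random half, several times in succession, and then carrying information back across the walls by convexity. The procedure is reminiscent of the averaging along unipotent subgroups in \cite{BFH}.

In section \ref{flats} we set up random flats, using uniform measures of the kind found in \cite{BCL}. Section \ref{rate} treats the rate of escape. In section \ref{equi} we prove an exponential equidistribution estimate. It is modeled on an estimate of Lafforgue for $\mathrm{SL}_3$ \cite{Laf}, which was extended to $\widetilde{A}_2$-buildings in \cite{LSW}. The main theorem is proved in section \ref{proof}. In sections \ref{escorts} and \ref{linear} we use geodesic escorts to embed the building at infinity into that of an algebraic group, and then recover the Moufang property. Section \ref{examples} contains examples, and some elementary geometric facts are collected in an appendix.

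\section{Statement of the Main Theorem}
\label{statement}

Throughout, $\B$ is a thick locally finite Euclidean building of type $\widetilde{A}_2$, $\widetilde{C}_2$ or $\widetilde{G}_2$, with its CAT(0) metric and its complete system of apartments. We let $\Gamma$ be a group acting properly and cocompactly on $\B$ by automorphisms. All distance functions are denoted by $d$.

\begin{theorem}[Main Theorem]
\label{main}
Suppose that $\Gamma$ acts by isometries on a complete CAT(0) space $X$. Then there exists $\lambda \ge 0$ such that for all $x_0 \in X$ and $y_0 \in \B$:
\[d(x_0,\gamma x_0) = \big(\lambda + o(1)\big)\, d(y_0,\gamma y_0)\quad\text{when } \gamma \to \infty \text{ in } \Gamma.\]
\end{theorem}

In particular, the translation length $\lim_n d(x_0,\gamma^nx_0)/n$ of each $\gamma \in \Gamma$ on $X$ is $\lambda$ times its translation length on $\B$. If $\lambda > 0$ then the action on $X$ is proper and the orbit map is a quasi-isometric embedding.

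The boundary $\Delta$ of $\B$ is a thick generalized $m$-gon, where $m = 3$, $4$ or $6$ according to the type. With the angular metric it is a graph whose edges have length $\pi/m$. Its apartments are the cycles with $2m$ edges, and a root is half of an apartment, bounded by two opposite vertices.

\begin{definition}[Bruhat--Tits Building]
The polygon $\Delta$ is Moufang if, for any two apartments containing a common root, there is an automorphism of $\Delta$ which takes one to the other and fixes every edge at every interior vertex of the root. In this case $\B$ is said to be Bruhat--Tits, and otherwise exotic.
\end{definition}

Locally finite Bruhat--Tits buildings are those of simple algebraic groups over local fields (see \cite{Weiss}).

\begin{theorem}[Non-Linearity]
\label{nonlinear}
If $\B$ is exotic then every finite dimensional linear representation of $\Gamma$, over any field, has finite image.
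\end{theorem}

Both theorems follow from the corresponding statements for a subgroup of finite index. We therefore assume that $\Gamma$ preserves types.

The stabilizer of a vertex of $\B$ is finite, so it fixes a point of $X$. Hence there is an equivariant map from the vertices of $\B$ to $X$. Fix an order on the types, and extend the map by sending each open simplex to the image of its vertex of least type. We obtain an equivariant map $f:\B \to X$ with $d(f(y),f(y')) \le Cd(y,y') + C$ for some constant $C$. Theorem \ref{main} is a consequence of the following statement, which is the one we will prove:
\begin{equation}
\label{homothety}
\frac{d(f(y),f(y'))}{d(y,y')} \to \lambda \quad\text{uniformly when } d(y,y') \to +\infty.
\end{equation}

\section{Random Flats}
\label{flats}

Let $\A$ be the model apartment, with a special vertex as origin. The affine Weyl group is $\Lambda \rtimes W$, where $\Lambda$ is a lattice of translations and $W$ is dihedral of order $2m$. The triangles of $\A$ and $\B$ will be called alcoves.

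Each closed half-apartment of $\A$ has the form $\{\alpha_i \ge r\}$, where $\alpha_1,\ldots,\alpha_{2m}$ are linear forms of norm one which we call directions. We number them cyclically, so that $\alpha_{i+m} = -\alpha_i$. An interval is a set $I$ of at most $m$ consecutive directions, and we put
\[K_I = \{p \in \A: \alpha(p) \ge 0 \text{ for all }\alpha \in I\}.\]
The directions which are bounded below on $K_I$ are exactly those in $I$. If $|I| = m$ then $K_I$ is a Weyl sector, and $K_\emptyset = \A$.

\begin{definition}[Region, Flat]
A region is an intersection of half-apartments with non-empty interior ($\A$ itself included). We write $\Hh(C)$ for the set of half-apartments containing $C$, and $C \vee D$ for the smallest region containing $C \cup D$.

A flat is a type-preserving isometric embedding $F:\A \to \B$. An embedding of a region is the restriction of a flat to it.
\end{definition}

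We will use the following standard facts (see \cite{AB}, and \cite{Par} for the last one).
\begin{itemize}
\item Two flats which agree on a set containing an alcove agree on the smallest region containing that set.
\item Any map from a set of alcoves of $\A$ to $\B$ which preserves the Weyl distance extends to a flat.
\item To each half-apartment $h$ corresponds an integer $q_h \ge 2$ such that every flat sends the panels of $\partial h$ to panels lying in exactly $q_h + 1$ alcoves. This number is invariant under $\Lambda \rtimes W$.
\end{itemize}

\begin{lemma}[Counting Extensions]
\label{count}
Let $C \subset D$ be regions with $\Hh(C)\setminus\Hh(D)$ finite.
\begin{enumerate}
\item If $C \neq D$ there is $h \in \Hh(C)\setminus \Hh(D)$ with $\Hh(D \cap h) = \Hh(D) \cup \{h\}$.
\item Each embedding of $C$ has exactly $\prod_{h \in \Hh(C)\setminus\Hh(D)}q_h$ extensions to $D$.
\end{enumerate}
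\end{lemma}
\begin{proof}
Choose $h \in \Hh(C)\setminus \Hh(D)$ with $D \cap h$ maximal. If $h'$ contains $D \cap h$ but not $D$, then $D \cap h' = D \cap h$. The two walls therefore meet the interior of $D$ in the same segment, so $h' = h$.

For the second claim we may suppose, by induction, that $C = D \cap h$ with $h$ as above. Take adjacent alcoves $a \subset C$ and $a' \subset D$ separated by $\partial h$, so that $D = C \vee a'$. An extension is determined by the image of $a'$. This image must be one of the $q_h$ other alcoves on the corresponding panel of the image of $a$. Each such choice preserves Weyl distances, because all alcoves of $C$ are closer to $a$ than to $a'$. Hence each choice occurs.
\end{proof}

If $C$ is any region and $D$ is a bounded one then $\Hh(C)\setminus\Hh(C \vee D)$ is finite. By Lemma \ref{count} the following definition is consistent.

\begin{definition}[Random Extension]
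Given a region $C$ and a flat $F$, we denote by $E_C(F,\cdot)$ the law of the random flat which agrees with $F$ on $C$ and whose restriction to $C \vee D$ is uniformly distributed for each bounded region $D$.
\end{definition}

The Markov kernel $E_C$ acts on functions by $\varphi \mapsto E_C\varphi$ and on measures by $\nu \mapsto \nu E_C$. If $C \subset D$ then $E_CE_D = E_DE_C = E_C$. We say that a function $\varphi$ of a flat depends on $D$ if $\varphi(F)$ is determined by $F|_D$.

\begin{lemma}[Markov Property]
\label{markov}
Let $C' \subset C$ and $D$ be regions such that every half-apartment containing $C'$ contains $C$ or $D$. Then the restriction to $D$ has the same law under $E_C(F,\cdot)$ as under $E_{C'}(F,\cdot)$.
\end{lemma}
\begin{proof}
We may suppose that $D$ is bounded. Restriction is an injective map from the extensions of $F|_C$ to $C \vee D$ into the extensions of $F|_{C'}$ to $C' \vee D$. By hypothesis $\Hh(C)\setminus\Hh(D) = \Hh(C')\setminus\Hh(D)$, so the two sets have the same size by Lemma \ref{count}.
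\end{proof}

Call two regions $C,D$ independent if $C \cap D$ is a region and $\Hh(C \cap D) = \Hh(C) \cup \Hh(D)$. For such regions Lemma \ref{markov} gives
\[E_CE_D = E_DE_C = E_{C \cap D}.\]

\begin{lemma}
\label{cones}
Let $I$ and $I \cup \{\beta\}$ be distinct intervals, let $x \in \Lambda$, and let $h$ be a half-apartment with direction $\beta$ containing $x$. Then $x + K_I$ and $h$ are independent.
\end{lemma}
\begin{proof}
The intersection contains $x + K_{I \cup \{\beta\}}$, so a half-apartment containing it has direction in $I \cup \{\beta\}$. If the direction is in $I$ then the half-apartment contains $x + K_I$. If it is $\beta$ then the half-apartment contains $h$, because $x + K_I$ meets $\partial h$.
\end{proof}

We now introduce the invariant measure. Given a bounded region $D$ and an alcove $a \subset D$, assign the mass $\prod_{h \in \Hh(a)\setminus\Hh(D)}q_h^{-1}$ to the set of flats extending a given embedding of $D$. Replacing $a$ by an adjacent alcove of $D$ exchanges one half-apartment for its opposite, so the mass does not depend on $a$. By Lemma \ref{count} this defines a measure on the space of flats. It is invariant under $\Gamma$ and under precomposition with $\Lambda \rtimes W$. Since $\Gamma$ acts properly and cocompactly, the quotient measure is finite, and we normalize it to a probability $P$.

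From now on $L^2$ is the space of $\Gamma$-invariant functions of a flat which are square integrable for $P$. On this space $E_C$ is the conditional expectation given $F|_C$, and hence an orthogonal projection. For bounded $C$ this is immediate. The general case follows because, on functions depending on a given bounded region, $E_C$ agrees with $E_{C'}$ for all sufficiently large bounded $C' \subset C$.

\begin{lemma}[Opposite Sectors]
\label{opposite}
Let $S$ be a Weyl sector, let $y \in \Lambda$, and let $a$ be the alcove of $y - S$ at $y$. The restriction to $y - S$ has the same law under $E_{(y+S) \vee a}(F,\cdot)$ as under $E_a(F,\cdot)$.

Consequently, there is a constant $C_0$, depending only on $\Gamma$ and $\B$, such that every $\Gamma$-invariant function $\varphi \ge 0$ depending on $y - S$ satisfies
\[E_{y+S}\,\varphi \le C_0\int \varphi \dP \quad\text{at every flat}.\]
\end{lemma}
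\begin{proof}
A half-apartment containing $a$ contains $y$, and therefore contains $y+S$ or $y - S$. So Lemma \ref{markov} applies, and $E_{y+S}\,\varphi = E_{y+S}E_a\varphi$. The function $E_a\varphi$ takes one value for each of the finitely many $\Gamma$-orbits of alcoves, and $\int \varphi \dP$ is an average of these values with fixed positive weights.
\end{proof}

\section{Rate of Escape}
\label{rate}

We will need rates of escape for the distance in $X$ and, in section \ref{escorts}, for some non-symmetric relatives of it.

\begin{proposition}[Rate of Escape for Random Flats]
\label{kingman}
Let $\delta:\B \times \B \to [0,+\infty)$ be a $\Gamma$-invariant Borel function which satisfies the triangle inequality and $\delta \le Cd + C$ for some $C$. Then there is a $W$-invariant function $\ell:\A \to [0,+\infty)$ such that for all $p,p' \in \A$:
\[\frac{\delta(F(Tp),F(Tp'))}{T} \to \ell(p'-p)\quad\text{in }L^2\text{ when }T \to +\infty.\]
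\end{proposition}
\begin{proof}
Fix $v \in \Lambda$. The process $\delta(F(kv),F(lv))$, for $k < l$, is stationary and subadditive. By Kingman's theorem \cite{King} the limits
\[R^+(F) = \lim_{n \to +\infty}\frac{\delta(F(0),F(nv))}{n},\qquad R^-(F) = \lim_{n \to +\infty}\frac{\delta(F(-nv),F(0))}{n}\]
exist almost everywhere and in $L^2$. The second sequence is obtained from the first by shifting, and $R^+$ is shift invariant. Hence the past and future rates coincide almost everywhere (compare with \cite[Section 9]{Lessa}). We will show that their common value $R$ is constant.

The function $R^+$ depends on any region containing a ray parallel to $v$, and $R^-$ on any region containing a ray parallel to $-v$. Hence $E_hR = R$ for every half-apartment $h$. Also, if $S$ is a Weyl sector containing $v$, then $E_{x+S}R = E_{x'-S}R = R$ for all $x,x' \in \Lambda$.

Given an alcove $a$, choose $x,x'$ so that the bounded region $D = (x+S) \cap (x'-S)$ contains $a$. The two sectors are independent, because $D$ contains $x$ and $x'$. Thus $E_DR = R$. If $D \neq a$, Lemma \ref{count} provides $h \supset a$ such that $D$ and $h$ are independent and $D \cap h \neq D$, and then $E_{D \cap h}R = R$. After finitely many steps we get $E_aR = R$. That is, $R(F) = r_a(F(a))$ for a function $r_a$ on the alcoves of $\B$.

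If $a,a'$ share a panel of type $s$, then $r_a(c) = r_{a'}(c')$ for any two distinct alcoves $c,c'$ sharing a panel of type $s$. By thickness, $r_a$ is constant on the alcoves of each panel. So it is constant, with a value which we call $\ell(v)$.

The function $\ell$ is positively homogeneous and Lipschitz on $\Lambda$, and it is $W$-invariant because $P$ is. It therefore extends to $\A$. The stated convergence follows from the invariance of $P$ under $\Lambda$, by approximating $p'-p$ with rational multiples of elements of $\Lambda$.
\end{proof}

\begin{corollary}
\label{lambda}
For $\delta(y,y') = d(f(y),f(y'))$ there exists $\lambda \ge 0$ such that $\ell(v) = \lambda|v|$ for all $v \in \A$.
\end{corollary}
\begin{proof}
In this case $\ell$ is a seminorm. Integrating the quadrilateral inequality (see Appendix) over the images of large parallelograms gives
\[\ell(v+v')^2 + \ell(v-v')^2 \le 2\ell(v)^2 + 2\ell(v')^2.\]
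The same inequality applied to $v+v'$ and $v-v'$ is the reverse one. So $\ell^2$ is a quadratic form. It is invariant under $W$, which acts irreducibly, and hence it is a multiple of $|\cdot|^2$.
\end{proof}

\section{Equidistribution}
\label{equi}

Lemma \ref{opposite} says that, given a flat on a Weyl sector, the flat is still generic on the opposite side. The purpose of this section is to prove something similar for a cone made of two Weyl sectors.

Put $\beta = \alpha_2$ and choose $z \in \Lambda$ with $\beta(z) = 0 < \alpha_1(z)$. The directions positive on $z$ are $\alpha_{3-m},\ldots,\alpha_1$, and we denote the corresponding cone by $K$. The directions negative on $z$ are $\alpha_3,\ldots,\alpha_{m+1}$. Since the numbering can start anywhere, $K$ stands for any of the cones $K_I$ with $|I| = m-1$. We also set
\[C^+ = \{\alpha_1 \ge 0\},\quad C^- = \{\alpha_3 \ge 0,\ldots,\alpha_m \ge 0\},\quad h_j = jw + \{\beta \ge 0\}.\]
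Here $j \in \mathbb{Z}$, and $w \in \Lambda$ is chosen with $\beta(w)$ so large that $h_{-1}$ contains all alcoves at the origin. By Lemma \ref{cones}, both $E_{C^+}$ and $E_{C^-}$ commute with $E_{h_j}$ for $j \le 0$.

\begin{lemma}
\label{gap}
There exists $\rho \in (0,1)$ such that $\|E_{C^+}E_{C^-}\chi\| \le \rho\|\chi\|$ for all $\chi \in L^2$ with $E_{h_{-1}}\chi = 0$.
\end{lemma}
\begin{proof}
Let $S = \{\alpha_1 \ge 0,\ \alpha_m \ge 0\}$, which is a Weyl sector, and let $a^+$ and $a^-$ be the alcoves of $S$ and $-S$ at the origin. Put
\[S' = S \vee a^-,\qquad E = E_{C^+},\qquad E' = E_{\{\alpha_m \ge 0\}},\qquad Q = EE'E\cdots,\]
where $Q$ has $m$ factors. We claim that there is $\epsilon > 0$ such that, as kernels,
\begin{equation}
\label{doeblin}
QQ^* \ge \epsilon E_{S'}.
\end{equation}

We first describe how a flat grows by one sector. Let $D$ be a convex union of at most $m$ Weyl sectors, let $\tau$ be a Weyl sector adjacent to $D$ along a boundary ray $l$, and let $b$ be the first alcove of $\tau$, i.e.\ the one at the origin. Under $E_D$, the image of $b$ is uniformly distributed among the alcoves on the relevant panel, except the one in the image of $D$. A half-apartment containing $b \vee l$ but not $\tau$ has its wall parallel to $l$, and so contains $D \vee b$. By Lemma \ref{markov}, given the image of $b$, the embedding of $\tau$ is a random extension of the embedding of $b \vee l$.

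So, identifying all Weyl sectors by means of $W$, the law of the new sector depends only on its first alcove and on the boundary ray which it shares with the old one. We call this operation a step to the given alcove.

Now let $\sigma_0$ be an embedded sector with first alcove $c_0$. Let $c_0,c_1,\ldots,c_m$ be a gallery around its apex with alternating types and $c_{i+1} \neq c_i$. Perform steps to $c_1,\ldots,c_m$ in turn. The resulting sectors have the law of $m$ consecutive sectors in a random extension of $\sigma_0$, conditioned on their first alcoves. The last sector is opposite to $\sigma_0$, and $c_0,c_m$ determine the gallery. By Lemma \ref{opposite}, the last sector is a random extension of the alcove $c_m$, whatever $\sigma_0$ is.

The kernels $E$ and $E'$ do not change $F|_S$, and given $F|_S$ a flat is determined by its restriction to $-S$. Each kernel acts on this restriction by a step across one of its two boundary rays. The new first alcove is chosen uniformly among the alcoves on that panel which are opposite to $F(a^+)$ in the link of $F(0)$, and there are at least two of these. Hence there is a gallery as above, starting at $c_0 = F(a^-)$, which $Q$ follows with probability at least $(\max_h q_h)^{-m}$. The kernel $Q^*$ follows it backwards with probability at least the same number. On this event the final restriction to $-S$ is a random extension of $c_0$. By Lemma \ref{opposite} this proves \eqref{doeblin}.

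The operator $QQ^* - \epsilon E_{S'}$ is self-adjoint and has a non-negative kernel of mass $1-\epsilon$, so its norm is at most $1 - \epsilon$. Let $\chi' = E_{C^-}\chi$. Then $E_{h_{-1}}\chi' = 0$, and since $S' \subset h_{-1}$ we get $E_{S'}\chi' = 0$. Hence $\|Q^*\chi'\|^2 \le (1-\epsilon)\|\chi'\|^2$. On the other hand $E'\chi' = \chi'$, so that
\[m\|\chi' - E\chi'\| \ge \|\chi' - Q^*\chi'\| \ge (1 - \sqrt{1-\epsilon})\|\chi'\|.\]
The lemma follows because $\|E\chi'\|^2 = \|\chi'\|^2 - \|\chi' - E\chi'\|^2$.
\end{proof}

The contraction given by Lemma \ref{gap} can be iterated along $z$, provided we treat one strip at a time.

\begin{lemma}
\label{decay}
There exists $M \in \mathbb{N}$ such that for all $N \in \mathbb{N}$:
\[\|E_{Nz + C^+}\,E_{C^-}\,(E_{h_{-2}} - E_{h_{-1}})\| \le \rho^{N/M}.\]
\end{lemma}
\begin{proof}
Write $A_k = E_{kz+C^+}$ and $B_k = E_{kz + C^-}$. For $k \le l$ one has $A_lA_k = A_l$ and $B_lB_k = B_k$. By Lemma \ref{cones} all these projections preserve the range $V$ of $E_{h_{-2}} - E_{h_{-1}}$. By Lemma \ref{gap} the norm of $A_kB_k$ on $V$ is at most $\rho$.

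Let $p$ be the corner of the cone $D^+ = C^+ \cap h_{-2}$. Choose $M$ so large that $p \in Mz + C^-$, and put $D^- = (Mz + C^-) \cap h_{-2}$. The intersection $D^+ \cap D^-$ contains $p + S$ and $Mz$, where $S$ is the sector of the previous proof. A half-apartment containing it has direction $\alpha_i$ with $1 \le i \le m$. If $i \le 2$ it contains $D^+$, and if $i \ge 3$ it contains $D^-$. So $D^+$ and $D^-$ are independent. On $V$ we have $A_0 = E_{D^+}$ and $B_M = E_{D^-}$. After translating, we conclude that $A_k$ commutes with $B_{k+M}$ on $V$ for all $k$.

Given $\chi \in V$ put $\chi_k = A_{kM}B_0\chi$. By the commutation just proved, $B_{(k+1)M}\chi_k = \chi_k$. Therefore
\[\chi_{k+1} = A_{(k+1)M}\,\chi_k = A_{(k+1)M}B_{(k+1)M}\,\chi_k,\]
and by induction $\|\chi_k\| \le \rho^{k+1}\|\chi\|$. Take $k = \lfloor N/M \rfloor$.
\end{proof}

\begin{proposition}[Equidistribution]
\label{equidistribution}
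There are constants $C,\kappa > 0$ with the following property. If a $\Gamma$-invariant function $0 \le \varphi \le 1$ depends on the disk $D_R$ of radius $R \ge 1$ about the origin, then for all $N \in \mathbb{N}$:
\[E_{Nz+K}\,\varphi \le C_0\int\varphi\dP + e^{CR - \kappa N}\quad\text{at every flat}.\]
\end{proposition}
\begin{proof}
We may assume that $N/R$ exceeds a large constant, since otherwise the estimate is trivial for a suitable $C$. Let $j$ be the least integer with $j\beta(w) \ge R$ and put $y = \lfloor N/2 \rfloor z + jw$. Let $S_1$ be the Weyl sector $K \cap \{\beta \ge 0\}$. Then $Nz + K \subset y + K$ and $D_R \subset y - S_1$. It suffices to bound $g = E_{y+K}\,\varphi$.

By Lemmas \ref{cones} and \ref{opposite},
\[E_{y+K}E_{h_j}\varphi = E_{y+S_1}\varphi \le C_0\int\varphi\dP.\]
Since $D_R \subset h_{-j}$, the remainder is
\[\psi = g - E_{y+K}E_{h_j}\varphi = \sum_{i=-j}^{j-1}E_{y+K}(E_{h_i} - E_{h_{i+1}})\varphi.\]

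There is an integer $N_0 = O(R)$ such that the points $y_i = N_0z + (i+2)w$, for $-j \le i < j$, satisfy
\[D_R \subset y_i + C^-,\qquad y + K \subset y_i + N_1z + C^+,\qquad\text{where } N_1 = \lfloor N/2 \rfloor - 2N_0.\]
The projection $E_{y_i + C^-}$ fixes $\varphi$ and commutes with $E_{h_i}$ and $E_{h_{i+1}}$. So the $i$-th term of the sum equals
\[E_{y+K}\,E_{y_i + N_1z + C^+}\,E_{y_i + C^-}\,(E_{h_i} - E_{h_{i+1}})\varphi.\]
Lemma \ref{decay}, translated by $y_i$, now gives $\|\psi\| \le 2j\rho^{N_1/M}$.

To obtain a pointwise bound we show that $g$ depends on a small region. Consider the strip $\Sigma = \{|\beta| \le \beta(y)\}$ and the region $D = (y + N_2z - K) \cap \Sigma$, which contains $D_R$. Choose $N_2 = O(R)$ so large that $D' = (y+K) \cap D$ meets both sides of $\Sigma$. Notice that $D'$ contains $y$ and $y + N_2z$. So a half-apartment containing $D'$ contains $y+K$ if its direction is positive on $z$, and contains $D$ otherwise. By Lemma \ref{markov}, $g$ depends on $D'$.

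The diameter of $D'$ is $O(R)$, so only $O(R)$ walls meet it. Hence $g$ takes each of its values with probability at least $e^{-O(R)}$. If one of these values is $C_0\int\varphi\dP + \eta$ with $\eta > 0$, then $\psi \ge \eta$ wherever it is taken. Thus $\eta \le e^{O(R)}\|\psi\|$, and the proposition follows.
\end{proof}

\section{Proof of the Main Theorem}
\label{proof}

Let $\lambda$ be given by Corollary \ref{lambda}. We say that a map $\Phi$ from $\A$ to a metric space is homothetic on a set if $d(\Phi(p),\Phi(p')) = \lambda|p-p'|$ for all $p,p'$ in that set.

Fix a sequence $T_n \to +\infty$ and a non-principal ultrafilter $\omega$. Let $\nu = (\nu_n)$ be a sequence of probability measures on the space of flats. The measurable, countably valued maps from this space to $X$ which are at finite $L^2(\nu_n)$ distance from $F \mapsto f(F(0))$ form a CAT(0) space. We divide its metric by $T_n$ and take the ultralimit based at these maps, which is again CAT(0) (see \cite[II.3]{BH}). The maps $F \mapsto f(F(T_np))$ define a point $\Phi_\nu(p)$ of the ultralimit. The map $\Phi_\nu$ is Lipschitz on $\A$, and
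\[d(\Phi_\nu(p),\Phi_\nu(p'))^2 = \lim_\omega \frac{1}{T_n^2}\int d\big(f(F(T_np)),f(F(T_np'))\big)^2\,\mathrm{d}\nu_n(F).\]

\begin{definition}[Free Sequence]
Let $I$ be an interval. The sequence $\nu$ is $I$-free at $p \in \A$ if there are $\eta > 0$ and regions $C_n$ such that, for all large $n$, one has $\nu_nE_{C_n} = \nu_n$ and
\[\alpha \ge T_n(\alpha(p) + \eta) \text{ on }C_n\text{ for all }\alpha \in I.\]
\end{definition}

Observe that $\nu_n$ is then invariant under $E_C$ for every region $C \supset C_n$. Taking $C_n = \A$ shows that every sequence is $\emptyset$-free at every point.

\begin{proposition}
\label{induction}
If $|I| \le m-1$ and $\nu$ is $I$-free at $p$, then $\Phi_\nu$ is homothetic on a neighborhood of $p$.
\end{proposition}
\begin{proof}
By precomposing the flats with elements of $\Lambda$ at bounded distance from $T_np$, we may assume $p = 0$. We use descending induction on $|I|$.

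Suppose $|I| = m-1$, so that $K_I = K$ in the notation of section \ref{equi}. For some $t > 0$ and all large $n$, the measure $\nu_n$ is invariant under $E_{\lfloor tT_n \rfloor z + K}$. Take $\epsilon < \kappa t/C$, with the constants of Proposition \ref{equidistribution}, and two points $p,p'$ of norm less than $\epsilon$. The function
\[\varphi_n(F) = \min\left(1,\ \left|\frac{d(f(F(T_np)),f(F(T_np')))}{T_n} - \lambda|p-p'|\right|\right)\]
depends on the disk of radius $\epsilon T_n$, and $\int\varphi_n\dP \to 0$ by Corollary \ref{lambda}. Proposition \ref{equidistribution} gives $\int\varphi_n\,\mathrm{d}\nu_n \to 0$. The quotients appearing in $\varphi_n$ are uniformly bounded, so $d(\Phi_\nu(p),\Phi_\nu(p')) = \lambda|p-p'|$.

Now suppose $|I| \le m-2$. Let $\beta,\beta'$ be the two directions adjacent to the ends of $I$ (any two consecutive directions if $I$ is empty). They are not proportional, and $I \cup \{\beta,\beta'\}$ is an interval. Choose $x \in \A$ with $|x| < \eta$ on which all directions of this interval are positive, and let $r_0$ be the least of their values at $x$. Take $x_n \in \Lambda$ at bounded distance from $T_nx$. Then $\nu_n$ is invariant under $E_{x_n + K_I}$ for large $n$. Let $U$ be the open disk of radius $r_0$ about $0$.

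Given $r$ with $|r| < r_0$, choose half-apartments $H_n = \{\beta \ge r_n\}$ with $r_n/T_n \to r$, and put $\nu'_n = \nu_nE_{H_n}$. For large $n$ we have $x_n \in H_n$, so by Lemma \ref{cones}
\[\nu'_n = \nu_nE_{x_n+K_I}E_{H_n} = \nu_nE_{(x_n + K_I) \cap H_n}.\]
The new sequence has the following properties:
\begin{enumerate}
\item It is $I$-free at $0$.
\item It is $(I \cup \{\beta\})$-free at every point of $U \cap \{\beta < r\}$.
\item The maps $\Phi_{\nu'}$ and $\Phi_\nu$ induce the same distances on $\{\beta \ge r\}$.
\end{enumerate}
The last one holds because $E_{H_n}$ does not change a flat on $H_n$.

By the second property, the inductive hypothesis and Lemma \ref{localglobal}, the map $\Phi_{\nu'}$ is homothetic on $U \cap \{\beta \le r\}$. By the third, $\Phi_\nu$ is homothetic on the chord $U \cap \{\beta = r\}$. The same argument applies to $\beta'$. We have shown that, for any sequence which is $I$-free at $0$, the associated map is homothetic on every chord parallel to $\ker\beta$ or $\ker\beta'$ of some disk about $0$.

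Finally take $r = 0$. By the first property, the conclusion just reached applies to $\nu'$. Since $\Phi_{\nu'}$ is also homothetic on $U \cap \{\beta \le 0\}$, Lemma \ref{crossing} shows that it is homothetic near $0$. By the third property, $\Phi_\nu$ is homothetic on a small half-disk in $\{\beta \ge 0\}$. A second application of Lemma \ref{crossing} shows that $\Phi_\nu$ is homothetic near $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that \eqref{homothety} fails. Then there are $y_n,y_n' \in \B$ with $T_n = d(y_n,y_n') \to +\infty$ such that $d(f(y_n),f(y_n'))/T_n$ converges to a number other than $\lambda$. Choose flats $F_n$ with $y_n = F_n(p_n)$ and $y_n' = F_n(p_n')$, where $p_n$ is bounded. Passing to a subsequence, $p_n'/T_n$ converges to a unit vector $v$.

Let $\nu_n$ be the Dirac mass at $F_n$. By Proposition \ref{induction} with $I = \emptyset$, the map $\Phi_\nu$ is homothetic near every point. By Lemma \ref{localglobal} it is homothetic on $\A$. Hence $d(\Phi_\nu(0),\Phi_\nu(v)) = \lambda$, which is a contradiction.
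\end{proof}

\section{Geodesic Escorts}
\label{escorts}

In this section $G$ is a connected split semisimple algebraic group over a local field $\K$. The space $X$ is the symmetric space or Bruhat--Tits building of $G(\K)$, and $\Gamma$ acts on it through a homomorphism to $G(\K)$. We assume that $\lambda > 0$.

Recall that $X$ carries an invariant vector valued distance $\vec{d}$, with values in a closed Weyl chamber (see \cite{KLM1} and \cite{KLM2}). It has the following properties:
\begin{itemize}
\item $|\vec{d}| = d$, and $\vec{d}$ is $1$-Lipschitz in each variable.
\item The composition of $\vec{d}$ with any fundamental weight satisfies the triangle inequality.
\item If $x_2$ is the midpoint of $x_1$ and $x_3$, then $\vec{d}(x_1,x_2) = \vec{d}(x_2,x_3)$.
\end{itemize}

We will use the following criterion for the existence of an escort, due to Kaimanovich for symmetric spaces and to Parkinson and Woess for buildings.

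\begin{theorem}[\cite{Kai}, \cite{PW}]
\label{regular}
Let $\{x_n\}_{n \ge 0} \subset X$ be a sequence such that $d(x_n,x_{n+1})$ is bounded and $\vec{d}(x_0,x_n)/n$ converges to a vector $L \neq 0$. Then there is a unit speed geodesic ray $c$ with $d(x_n,c(|L|n)) = o(n)$ when $n \to +\infty$.
\end{theorem}

The main theorem allows us to apply this criterion to every ray of $\B$.

\begin{proposition}[Boundary Map]
\label{boundary}
The image under $f$ of every geodesic ray of $\B$ is escorted by a geodesic ray of $X$. The induced map $\phi:\Delta \to \partial X$ is equivariant, and is an isometric embedding for the angular metrics.
\end{proposition}
\begin{proof}
Apply Proposition \ref{kingman} to each fundamental weight. For every $v \in \A$ we obtain a vector $L(v)$ such that $\vec{d}(f(F(0)),f(F(Tv)))/T \to L(v)$ in $L^2$. By Corollary \ref{lambda}, $|L(v)| = \lambda|v|$.

Any ray of $\B$ can be written as $r(t) = F_0(p + tv)$ with $F_0$ a flat and $|v| = 1$. Let $S$ be a Weyl sector containing $-v$. Given a large $T$, choose $y \in \Lambda$ at bounded distance from $p + Tv$. By Lemma \ref{opposite} there is a flat $F$, agreeing with $F_0$ on $y + S$, for which the points
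\[x_1 = f(F(y-Tv)),\qquad x_2 = f(F(y)),\qquad x_3 = f(F(y+Tv))\]
satisfy $\vec{d}(x_2,x_3) = TL(v) + o(T)$.

By \eqref{homothety}, the distances $d(x_1,x_2)$, $d(x_2,x_3)$ and $d(x_1,x_3)/2$ are all $\lambda T + o(T)$. The CAT(0) inequality then places $x_2$ within $o(T)$ of the midpoint of $x_1$ and $x_3$. So $\vec{d}(x_1,x_2) = TL(v) + o(T)$. The points $x_1$ and $x_2$ are at bounded distance from $f(r(0))$ and $f(r(T))$ respectively. Therefore Theorem \ref{regular} applies to the sequence $f(r(n))$.

Two rays of $X$ which stay at sublinear distance are asymptotic. Hence the endpoint of the escort depends only on the endpoint of $r$, and this defines an equivariant map $\phi$. In a complete CAT(0) space, the angle $\theta$ between the endpoints of two unit speed rays $r,r'$ is given by $2\sin(\theta/2) = \lim_t d(r(t),r'(t))/t$ (see \cite[II.9.8]{BH}). By \eqref{homothety}, $\phi$ preserves this angle.
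\end{proof}

\section{Linear Representations}
\label{linear}

We keep the notation of section \ref{escorts}, and assume in addition that the image of $\Gamma$ is Zariski dense in $G$.

The boundary $\partial X$ is the spherical building of $G(\K)$. The stabilizer of $\xi \in \partial X$ is a parabolic subgroup, and we write $U_\xi$ for the group of $\K$-points of its unipotent radical. We recall three standard facts.
\begin{itemize}
\item $U_\xi$ acts simply transitively on the antipodes of $\xi$.
\item $U_\xi$ fixes pointwise every closed chamber containing $\xi$.
\item If $\xi$ lies in the closure of the open simplex containing $\xi'$, then $U_\xi \subset U_{\xi'}$.
\end{itemize}

\begin{lemma}
\label{edges}
The image under $\phi$ of each edge of $\Delta$ lies in a closed chamber of $\partial X$.
\end{lemma}
\begin{proof}
Let $v,v'$ be the ends of the edge, and let $v''$ be a vertex opposite to $v'$. For every $\gamma \in \Gamma$ the combinatorial distance from $v$ to $\gamma v''$ has the parity of $m-1$. Hence $d(v,\gamma v'') \le \pi - \pi/m$.

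Choose chambers of $\partial X$ containing $\phi(v)$ and $\phi(v'')$. Opposition of chambers is a Zariski open condition, so some $\gamma \in \Gamma$ takes the second chamber to one opposite to the first. Let $\theta$ denote the type map from $\partial X$ to its model chamber. In the apartment spanned by the two opposite chambers, the antipode of $\gamma\phi(v'')$ lies in the first chamber and has type $\theta(\phi(v'))$. Therefore
\[\pi - d\big(\theta(\phi(v)),\theta(\phi(v'))\big) = d(\phi(v),\gamma\phi(v'')) \le \pi - \pi/m.\]

Since $\theta$ is $1$-Lipschitz, the distance between $\phi(v)$ and $\phi(v')$ equals the distance between their types. In an apartment containing the two points no wall separates them strictly, since reflecting one of them in that wall would reduce the distance without changing the types. So they lie in a common closed chamber, and so does the segment joining them.
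\end{proof}

The next proof adapts the classical argument which shows that a thick subpolygon of a Moufang polygon is Moufang (see \cite{VM}).

\begin{proposition}
\label{moufang}
Under the hypotheses of this section, $\Delta$ is Moufang.
\end{proposition}
\begin{proof}
Let $\mathcal{A},\mathcal{A}'$ be apartments of $\Delta$ containing a common root, and let $\iota:\mathcal{A} \to \mathcal{A}'$ be the isometry fixing that root. We write $-\xi$ for the antipode of $\xi$ in $\mathcal{A}$.

For each interior vertex $v$ of the root, let $u_v \in U_{\phi(v)}$ be the element taking $\phi(-v)$ to $\phi(\iota(-v))$. By Lemma \ref{edges} it fixes the image of every edge at $v$. The apartment $\mathcal{A}$ consists of two such edges, together with the segments joining their far ends to $-v$. These segments have length less than $\pi$, so they are determined by their endpoints. It follows that $u_v \circ \phi = \phi \circ \iota$ on $\mathcal{A}$.

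Suppose that $v,v'$ are adjacent interior vertices, and let $\xi$ be their midpoint. By Lemma \ref{edges} both $u_v$ and $u_{v'}$ belong to $U_{\phi(\xi)}$. They agree at the antipode $\phi(-\xi)$, and so they are equal. Hence all the $u_v$ coincide with a single element $u$.

Consider the set $\Delta_1$ of points $\xi \in \Delta$ with $u\phi(\xi) \in \phi(\Delta)$. It contains the segment between any two of its points at distance less than $\pi$. It also contains $\mathcal{A}$ and all edges at the interior vertices of the root. Since $m \ge 3$ there are two adjacent such vertices, and Lemma \ref{full} gives $\Delta_1 = \Delta$. The same argument applies to $u^{-1}$ and $\mathcal{A}'$. Therefore $\phi^{-1} \circ u \circ \phi$ is an automorphism of $\Delta$. It takes $\mathcal{A}$ to $\mathcal{A}'$ and fixes all edges at the interior vertices of the root.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonlinear}]
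Suppose that $\Gamma$ has a linear representation with infinite image. We may replace $\Gamma$ by a subgroup of finite index whenever convenient, and so assume that the Zariski closure of the image is connected.

If this closure is solvable then the image is an infinite finitely generated solvable group. So we may assume that $\Gamma$ maps onto $\mathbb{Z}$. Apply Theorem \ref{main} to the resulting action on $\mathbb{R}$. Some element has positive translation length, so $\lambda > 0$ and the action is proper. This makes $\Gamma$ virtually cyclic, which is impossible because $\B$ contains planes.

Hence, over an algebraically closed field, $\Gamma$ maps onto a Zariski dense subgroup of a connected adjoint simple group $G$. We now use two facts from Tits' proof of his alternative \cite{Tits72}. First, a finitely generated Zariski dense subgroup of $G$ contains a semisimple element of infinite order, and hence an element with an eigenvalue $t$ which is not a root of unity. Second, any finitely generated field containing $t$ embeds in a local field $\K$ in which $|t| \neq 1$ (\cite[Lemma 4.1]{Tits72}).

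Apply the second fact to a finitely generated field which contains $t$ and the matrix coefficients of $\Gamma$, and over which $G$ is defined and split. We obtain a Zariski dense homomorphism $\Gamma \to G(\K)$ for which some element has positive translation length on $X$. By Theorem \ref{main}, $\lambda > 0$. By Proposition \ref{moufang}, $\B$ is Bruhat--Tits.
\end{proof}

\section{Examples}
\label{examples}

\subsection{Lattices of type $\widetilde{C}_2$}

Cocompact lattices in buildings of type $\widetilde{C}_2$ are constructed in \cite{Kantor}, \cite{Essert} and \cite{TMW}. Whenever the building is exotic, Theorem \ref{nonlinear} applies to them. The lattices of \cite{TMW} are not residually finite, which already excludes faithful representations. The theorem excludes all representations with infinite image, and needs no information on finite quotients.

\subsection{Actions without fixed points}

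For a large class of spaces the case $\lambda = 0$ can be described further.

\begin{corollary}
Suppose that $X$ is a complete CAT(0) space which is proper or has finite telescopic dimension. If $\Gamma$ acts on $X$ with no fixed point in $X \cup \partial X$, then $\lambda > 0$. In particular the action is proper and its orbits are undistorted.
\end{corollary}
\begin{proof}
If $\lambda = 0$ then the simple random walk on $\Gamma$ has zero rate of escape in $X$. For spaces as in the statement, and in the absence of a fixed point in $\partial X$, Izeki's theorem \cite[Theorem A]{Izeki} then provides an invariant convex subset isometric to a Euclidean space. By property (T) (see \cite{Opp}), $\Gamma$ fixes a point in it.
\end{proof}

For arbitrary $X$, our argument gives only sublinear growth of orbits when $\lambda = 0$. When $\lambda > 0$ we do not prove that the error in Theorem \ref{main} is bounded, nor that $X$ contains a convex copy of $\B$.

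\subsection{Products of trees}

A product of two non-abelian free groups of finite rank acts properly and cocompactly on a product of two trees. It also acts on the first tree alone, and for this action the conclusion of Theorem \ref{main} fails. Here $m = 2$. The group $W$ is reducible, which affects Corollary \ref{lambda}, and there is no direction strictly between $\alpha_1$ and $\alpha_m$, which affects Lemma \ref{gap}.

\appendix
\addcontentsline{toc}{section}{Appendix: Convexity}
\section*{Appendix: Convexity}

We collect here the elementary facts about CAT(0) spaces and generalized polygons used above.

In a CAT(0) space, local geodesics are geodesics, and the distance between two linearly parametrized geodesics is a convex function (see \cite[II.1 and II.2]{BH}). Moreover, any four points satisfy the quadrilateral inequality:
\[d(x_1,x_3)^2 + d(x_2,x_4)^2 \le d(x_1,x_2)^2 + d(x_2,x_3)^2 + d(x_3,x_4)^2 + d(x_4,x_1)^2.\]
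In the next two lemmas $\Phi$ is a continuous map from $\A$ to a CAT(0) space, and `homothetic' refers to a fixed constant $\lambda \ge 0$.

\begin{lemma}
\label{localglobal}
If $\Phi$ is homothetic near each point of an open convex set, then it is homothetic on the closure of that set.
\end{lemma}
\begin{proof}
Each segment in the set is mapped to a local geodesic of speed $\lambda$, and hence to a geodesic. The statement for the closure follows by continuity.
\end{proof}

\begin{lemma}
\label{crossing}
Let $U$ be a disk about $0$ and let $e,e'$ be linearly independent vectors. Suppose that $\Phi$ is homothetic on each chord of $U$ parallel to $e$ or $e'$, and on one of the two halves of $U$ bounded by $\mathbb{R}e$. Then $\Phi$ is homothetic on a neighborhood of $0$.
\end{lemma}
\begin{proof}
Rescale $e'$ so that it lies in the interior of the given half-disk. Given $p_1,p_3$ close to $0$, complete them to a possibly degenerate parallelogram $p_1,p_2,p_3,p_4$ with sides parallel to $e$ and $e'$. The function
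\[s \mapsto d(\Phi(p_1 + se'),\Phi(p_3 + se'))\]
is convex on $[0,1]$, and equals $\lambda|p_1-p_3|$ on $[1/2,1]$. Hence $d(\Phi(p_1),\Phi(p_3)) \ge \lambda|p_1-p_3|$. The same holds for the other diagonal. The lengths of the four sides are multiplied by exactly $\lambda$, so the quadrilateral inequality and the parallelogram law force equality for both diagonals.
\end{proof}

The last lemma is a form of Tits' rigidity theorem for spherical buildings (compare with \cite[Section 1.8]{VM}).

\begin{lemma}
\label{full}
Let $\Delta_1 \subset \Delta$ contain the segment between any two of its points at distance less than $\pi$. Suppose that $\Delta_1$ contains an apartment $v_0,\ldots,v_{2m-1}$ and all edges at $v_0$ and $v_1$. Then $\Delta_1 = \Delta$.
\end{lemma}
\begin{proof}
Call a vertex full if all edges at it lie in $\Delta_1$. A vertex $y \in \Delta_1$ which is opposite to a full vertex $x$ is itself full, because each edge at $y$ lies on the segment from $y$ to some neighbor of $x$.

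Thus $v_{m+1}$ is full. By thickness it has a neighbor outside the apartment. This neighbor lies in $\Delta_1$ and is opposite to both $v_0$ and $v_2$, so $v_2$ is full. Continuing in this way, all vertices of the apartment are full.

Let $y$ be a neighbor of $v_0$ outside the apartment. The path $y,v_0,v_1,\ldots,v_m$ and the segment from $v_m$ to $y$ form an apartment in $\Delta_1$ through $v_0$ and $v_1$. So all its vertices are full too. The same applies to the neighbors of any vertex of any apartment obtained in this way. Since $\Delta$ is connected, every vertex is full.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Mathematics 248, Springer, 2008.

\bibitem{BCL} U. Bader, P.-E. Caprace and J. L\'ecureux, On the linearity of lattices in affine buildings and ergodicity of the singular Cartan flow, \emph{J. Amer. Math. Soc.} 32 (2019).

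\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.

\bibitem{BFH} A. Brown, D. Fisher and S. Hurtado, Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T), \emph{Ann. of Math.} 196 (2022).

\bibitem{Essert} J. Essert, A geometric construction of panel-regular lattices for buildings of types $\widetilde{A}_2$ and $\widetilde{C}_2$, \emph{Algebr. Geom. Topol.} 13 (2013).

\bibitem{HIJKW} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, Torsion subgroups and fixed-point rigidity in CAT(0) geometry, arXiv:2603.26158.

\bibitem{Izeki} H. Izeki, Isometric group actions with vanishing rate of escape on CAT(0) spaces, \emph{Geom. Funct. Anal.} 33 (2023).

\bibitem{Kai} V. A. Kaimanovich, Lyapunov exponents, symmetric spaces and a multiplicative ergodic theorem for semisimple Lie groups, \emph{J. Soviet Math.} 47 (1989).

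\bibitem{Kantor} W. M. Kantor, Generalized polygons, SCABs and GABs, in \emph{Buildings and the Geometry of Diagrams}, Lecture Notes in Math. 1181, Springer, 1986.

\bibitem{KLM1} M. Kapovich, B. Leeb and J. Millson, Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity, \emph{J. Differential Geom.} 81 (2009).

\bibitem{KLM2} M. Kapovich, B. Leeb and J. Millson, Polygons in buildings and their refined side lengths, \emph{Geom. Funct. Anal.} 19 (2009).

\bibitem{KM} A. Karlsson and G. A. Margulis, A multiplicative ergodic theorem and nonpositively curved spaces, \emph{Comm. Math. Phys.} 208 (1999).

\bibitem{King} J. F. C. Kingman, The ergodic theory of subadditive stochastic processes, \emph{J. Roy. Statist. Soc. Ser. B} 30 (1968).

\bibitem{Laf} V. Lafforgue, Un renforcement de la propri\'et\'e (T), \emph{Duke Math. J.} 143 (2008).

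\bibitem{LSW} J. L\'ecureux, M. de la Salle and S. Witzel, Strong property (T), weak amenability and $\ell^p$-cohomology in $\widetilde{A}_2$-buildings, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 57 (2024).

\bibitem{Lessa} P. Lessa, Rotation vectors for homeomorphisms of non-positively curved manifolds, arXiv:1001.0053.

\bibitem{Mar} G. A. Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

\bibitem{Opp} I. Oppenheim, Property (T) for groups acting on affine buildings, \emph{Bull. Lond. Math. Soc.} (2025).

\bibitem{Par} J. Parkinson, Buildings and Hecke algebras, \emph{J. Algebra} 297 (2006).

\bibitem{PW} J. Parkinson and W. Woess, Regular sequences and random walks in affine buildings, \emph{Ann. Inst. Fourier} 65 (2015).

\bibitem{Tits72} J. Tits, Free subgroups in linear groups, \emph{J. Algebra} 20 (1972).

\bibitem{Tits86} J. Tits, Immeubles de type affine, in \emph{Buildings and the Geometry of Diagrams}, Lecture Notes in Math. 1181, Springer, 1986.

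\bibitem{TMW} T. Titz Mite and S. Witzel, Non-residually finite $\widetilde{C}_2$-lattices, preprint, 2025.

\bibitem{VM} H. Van Maldeghem, \emph{Generalized Polygons}, Birkh\"auser, 1998.

\bibitem{Weiss} R. M. Weiss, \emph{The Structure of Affine Buildings}, Annals of Mathematics Studies 168, Princeton University Press, 2009.

\end{thebibliography}

\end{document}
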